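\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{table}{section}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IY}[2]{[#1\!:\!#2]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\Large Polynomial Size Monotone Formulas for\\ Weighted Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\small
Given $n$ nonnegative weights and a threshold $T$, the weighted threshold function accepts the subsets whose total weight is at least $T$. We show that every such function has a monotone formula of depth $O(\log n)$, and hence of polynomial size, however large the weights are. The formula can be computed in polynomial time. The best previous bounds that we know of, due to Beimel and Weinreb (2006), are depth $O(\log^2 n)$ and size $n^{O(\log n)}$. It follows that every weighted threshold access structure has a perfect linear secret sharing scheme with shares of polynomial size. The proof is a divide-and-conquer communication protocol, whose use of short intervals resembles that in the subset sum algorithm of Koiliaris and Xu.
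\end{abstract}

\section{Introduction}

Given weights $w_1,\ldots,w_n\geq 0$ and a threshold $T$, the \emph{weighted threshold function} $f:\{0,1\}^n\to\{0,1\}$ has $f(z)=1$ exactly when $\sum_i w_iz_i\geq T$. The function is monotone, but the obvious way to compute it is not, since it adds numbers in binary. The problem studied here is whether $f$ always has a polynomial size formula made of AND and OR gates alone.

For unit weights it does, by the sorting network of Ajtai, Koml\'os and Szemer\'edi \cite{AKS} or by Valiant's random construction \cite{Val}. Repeating variables extends this to polynomially bounded integer weights. Some functions, however, need weights as large as $2^{\Omega(n\log n)}$ \cite{Has94}. For arbitrary weights, Beimel and Weinreb \cite{BW} gave monotone circuits of polynomial size, unbounded fan-in and depth $O(\log n)$. These unfold into formulas of depth $O(\log^2 n)$ and size $n^{O(\log n)}$. To our knowledge neither bound has been improved since. Table~\ref{tab:previous} lists the known constructions.

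\begin{table}[t]
\def\arraystretch{1.4}
\centering\small
\begin{tabular}{m{4.2cm} l l m{4.9cm}}
\hline
\textbf{Result} & \textbf{Size} & \textbf{Depth} & \textbf{Comments}\\
\hline\hline
Ajtai et al.~\cite{AKS}, Valiant \cite{Val} & $\sigma^{O(1)}$ & $O(\log\sigma)$ & good for small weights\\
\hline
Goldmann et al.~\cite{GHR} & $n^{O(1)}$ & $O(\log n)$ & uses negations\\
\hline
Servedio \cite{Ser} & $n^{O(1)}$ & $O(\log n)$ & errs on a small constant fraction of the inputs\\
\hline
Beimel and Weinreb \cite{BW} & $n^{O(\log n)}$ & $O(\log^2 n)$ & monotone and exact\\
\hline
\textbf{this paper} & $n^{O(1)}$ & $O(\log n)$ & monotone and exact, Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{\small Formulas of fan-in two for a weighted threshold function of $n$ variables, whose integer weights sum to $\sigma$.}
\label{tab:previous}
\end{table}

Polynomial size was known once a requirement is dropped. With negations, two layers of majority gates suffice \cite{GHR,GK}. With a small constant error under the uniform distribution, so does a monotone formula \cite{Ser}.

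In the other direction, Chen, Oliveira and Servedio \cite{COS} proved that monotone majority circuits of constant depth need exponential size for some weighted threshold functions. Large weights are therefore provably harder than small ones for shallow monotone circuits. We show that for formulas they cost only a polynomial factor.

\subsection{Applications of weighted threshold functions.}

These functions describe covering knapsack constraints, weighted voting games and the gates of threshold circuits. The question about formulas is best known from \emph{secret sharing}. Here a dealer hands shares to $n$ parties, so that a coalition of weight at least $T$ can recover a secret and any lighter coalition learns nothing about it.

Shamir's paper \cite{Sha} already considers weights, with shares that grow linearly in them. The formulas of \cite{BW} give shares of size $n^{O(\log n)}$, and polynomial size was known under cryptographic assumptions \cite{BW}. Later work obtains short shares for special weights \cite{BTW}, with a gap between the privacy and reconstruction thresholds \cite{BHS,GJM}, or for an approximation of the access structure \cite{FG}. Whether exact, unconditionally secure schemes with polynomial shares exist for all weights has, as far as we know, remained open. Section~\ref{sec:apps} shows that they do.

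\subsection{Our contributions.}

Our main result is that every weighted threshold function with nonnegative weights has a monotone formula of depth $O(\log n)$. This is optimal up to the constant when the function depends on all its variables. Our second result is that the formula can be built in time polynomial in the length of the weights. Table~\ref{tab:ours} summarizes the consequences. The exponents of our polynomials are large, and we make no attempt to reduce them.

\begin{table}[t]
\def\arraystretch{1.4}
\centering\small
\begin{tabular}{l c c}
\hline
\textbf{Measure} & \textbf{Previous best} \cite{BW} & \textbf{This paper}\\
\hline\hline
monotone formula depth & $O(\log^2 n)$ & $O(\log n)$\\
\hline
monotone formula size & $n^{O(\log n)}$ & $n^{O(1)}$\\
\hline
share size, one bit secret & $n^{O(\log n)}$ & $n^{O(1)}$\\
\hline
depth of polynomial size monotone AND/OR circuits & $O(\log n)$ & $O(\log n/\log\log n)$\\
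\hline
\end{tabular}
\caption{\small Worst case bounds over all nonnegative weights. The last row allows unbounded fan-in.}
\label{tab:ours}
\end{table}

\subsection{Sketch of techniques.}

Koiliaris and Xu \cite{KX} accelerate divide-and-conquer for subset sum by charging each step for the \emph{length of an interval} that contains the numbers, and not for their magnitude. They cut the range at geometrically growing scales, subtract a common base from nearby numbers, and discard the sums that fall out of range. Their running times have since been improved \cite{Bri,Chan,JM,CMZ}. Short intervals play a similar role twice in our protocol, with communicated bits as the cost.

By a theorem of Karchmer and Wigderson \cite{KW}, it is enough to solve the following game with $O(\log n)$ bits. Alice has a set of weight at least $T$, Bob has a set of weight below $T$, and they must find an item that Alice has and Bob lacks.

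\paragraph{Sketch of the reduction.} At each scale, write every weight as a base plus a small offset, and record how far the bases fall short of $T$. Only an interval of $O(n)$ values matters. Alice and Bob thus get two sequences of small integers, essentially the carries used in \cite{BW}. Truncation of the weights at all scales also appears in \cite{GHR}. Let $\delta$ be Bob's sequence minus Alice's. It starts at zero and ends positive, and it suffices to find a place where it turns from zero to positive.

Binary search does this with $O(\log^2 n)$ bits. For the similar fork game, in which one looks for a place where two sequences stop agreeing, that cost is optimal \cite{GS}. Our game is easier because \emph{a negative entry of $\delta$ is also a solution}. The players may therefore act as if $\delta\geq0$, provided that they can locate a negative entry when this leads them astray.

\paragraph{Sketch of the search.} The players keep a weighted sum of the entries of $\delta$ inside $[0,1]$. A step doubles the coefficients to the left of a median and shrinks the others. The new sum lies in the short interval $[0,2]$, so its residue modulo $4$ determines it, and a constant number of bits gives a good approximation. Either the sum is still small, or the left part is nonzero and the right part can be dropped. The reweighting resembles binary search with noisy answers \cite{Hor,BZ}. Cheap approximate steps in a Karchmer--Wigderson protocol were used for symmetric functions, with negations, in \cite{BH}.

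\paragraph{Sketch of the repair.} If $\delta$ has negative entries, a sum may wrap around the modulus unnoticed. The number of wraps is an integer, and it can more than double in one step only on account of a negative entry. There are just $O(\log n)$ steps, so finding such a step is a problem with \emph{polynomial} weights, which the sorting network solves.

\paragraph{Paper organization.} Section~\ref{sec:reduce} reduces the game to a problem on two sequences, and Section~\ref{sec:search} solves that problem. Section~\ref{sec:construct} turns the protocol into an explicit formula. Section~\ref{sec:apps} gives the applications.

\section{The reduction to short intervals}
\label{sec:reduce}

\subsection{Notations.}

Let $\IY{a}{b}=\{a,a+1,\ldots,b\}$. We write $\ip{u}{v}$ for the inner product and $e_l$ for the $l$th unit vector. Inequalities between vectors are coordinatewise.

A \emph{monotone formula} is a binary tree of $\wedge$ and $\vee$ gates whose leaves are variables or constants. Its \emph{size} is the number of leaves, so depth $d$ implies size at most $2^d$. We assume that $n\geq2$ and that $f$ is not constant. In the \emph{game of $f$}, Alice has $x\in f^{-1}(1)$, Bob has $y\in f^{-1}(0)$, and they must agree on an index $i$ with $x_i=1$ and $y_i=0$. We use three published results.

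\begin{theorem}[\cite{KW}]\label{thm:kw}
The minimum depth of a monotone formula for $f$ equals the deterministic communication complexity of the game of $f$.
\end{theorem}

\begin{theorem}[\cite{AKS}]\label{thm:aks}
For $1\leq t\leq N$, the condition $z_1+\cdots+z_N\geq t$ has a monotone formula without constants, of depth $O(\log N)$, that can be built in $N^{O(1)}$ time.
\end{theorem}

\begin{theorem}[\cite{FT}]\label{thm:ft}
Given $c\in\mathbb{Q}^k$ and a positive integer $N$, one can compute in polynomial time a vector $\bar c\in\mathbb{Z}^k$ with $\|\bar c\|_\infty\leq 2^{4k^3}N^{k(k+2)}$, such that $\ip{c}{v}$ and $\ip{\bar c}{v}$ have the same sign for all $v\in\mathbb{Z}^k$ with $\|v\|_1\leq N-1$.
\end{theorem}

Real weights can be replaced by rational ones. Indeed, after scaling, $(w,T)$ solves the rational system $w\geq0$, $\ip{w}{x}\geq T$ for $x\in f^{-1}(1)$, and $\ip{w}{y}\leq T-1$ for $y\in f^{-1}(0)$. Now apply Theorem~\ref{thm:ft} to $c=(w,T)$ with $N=n+2$. From here on, the weights are nonnegative integers of $O(n^3)$ bits, and $T$ is a positive integer of $O(n^3)$ bits.

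\subsection{The case of small numbers.}

The next lemma is a standard consequence of Theorem~\ref{thm:aks}. We refer to its protocol as a \emph{sum game}.

\begin{lemma}\label{lem:sum}
Let $k\geq1$, $R\geq2$ and $\theta$ be public integers with $|\theta|<R$. Alice has $u\in\IY{-R}{R}^k$ with $\sum_j u_j\geq\theta$, and Bob has $v\in\IY{-R}{R}^k$ with $\sum_j v_j<\theta$. With $O(\log(kR))$ bits they can agree on an index $j$ and an integer $h$ such that $u_j\geq h>v_j$.

Moreover, Alice can ensure $u_j\geq h$ whatever Bob sends, and Bob can ensure $v_j<h$ whatever Alice sends.
\end{lemma}
\begin{proof}
Alice encodes $u$ by the $2kR$ truth values of $u_j\geq h$, for all $j$ and all $h\in\IY{1-R}{R}$. Her string has $kR+\sum_ju_j$ ones. Bob encodes $v$ in the same way. The formula of Theorem~\ref{thm:aks} with $t=kR+\theta$ is then true on her string and false on his.

They walk down from the root. At an $\vee$ gate Alice picks a child that is true for her, and at an $\wedge$ gate Bob picks a child that is false for him. Both children of a true $\wedge$ gate are true, so the current node stays true for Alice whatever Bob does. Symmetrically, it stays false for Bob. The leaf they reach is the pair $(j,h)$.
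\end{proof}

\subsection{From large weights to small sequences.}

Let $B=n+1$, and let $L\geq1$ be the least integer such that $B^L$ exceeds $T$ and all the weights. Then $L=O(n^3)$. For $l\in\IY{0}{L}$, define
\[
w^{(l)}_i=\bigl\lfloor w_i/B^{L-l}\bigr\rfloor,\qquad
T_l=\bigl\lceil T/B^{L-l}\bigr\rceil,\qquad
\Delta_l(z)=T_l-\ip{w^{(l)}}{z}.
\]
We call $\Delta_l(z)$ the \emph{deficit} of $z$ at level $l$. Observe that $\Delta_0(z)=1$ and $\Delta_L(z)=T-\ip{w}{z}$.

\begin{lemma}\label{lem:short}
If $f(x)=1$, then $\Delta_l(x)\leq n$ for all $l$. If $f(y)=0$, then $\Delta_l(y)\geq1$ for all $l$.
\end{lemma}
\begin{proof}
Let $s=B^{L-l}$. Each $w_i$ is the base $sw_i^{(l)}$ plus an offset in $[0,s)$. Hence $T\leq\ip{w}{x}\leq s(\ip{w^{(l)}}{x}+n)$, which gives $T_l\leq\ip{w^{(l)}}{x}+n$. Also $s\ip{w^{(l)}}{y}\leq\ip{w}{y}<T\leq sT_l$.
\end{proof}

The players clip their deficits to this short interval. Alice computes $\alpha$, and Bob computes $\beta$, where
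\[
\alpha_l=\max\{\Delta_l(x),0\}\in\IY{0}{n},\qquad
\beta_l=\min\{\Delta_l(y),n+1\}\in\IY{1}{n+1}.
\]
Let $\delta=\beta-\alpha$. Since $\alpha_0=\beta_0=1$ and $\alpha_L=0$, we have $\delta_0=0<\delta_L$. An index $l\in\IY{0}{L-1}$ is a \emph{break} if
\[
\delta_l<0\qquad\text{or}\qquad \delta_l=0<\delta_{l+1}.
\]

\begin{lemma}\label{lem:break}
Given a break $l$, the players can solve the game of $f$ with $O(\log n)$ more bits.
\end{lemma}
\begin{proof}
They exchange $\alpha_l,\alpha_{l+1},\beta_l,\beta_{l+1}$. We claim that
\begin{equation}\label{eq:gap}
\delta_{l+1}-B\delta_l>0 .
\end{equation}
This is clear if $\delta_l=0<\delta_{l+1}$. If $\delta_l\leq-1$, it follows from $\delta_{l+1}\geq1-n>-B$.

Let $d=w^{(l+1)}-Bw^{(l)}\in\IY{0}{n}^n$ be the vector of next digits, and let $\tau=T_{l+1}-BT_l\in\IY{-n}{0}$. For every $z$,
\[
\ip{d}{z}=\tau+B\Delta_l(z)-\Delta_{l+1}(z).
\]
As $\delta_l\leq0$, we have $1\leq\beta_l\leq\alpha_l\leq n$. So nothing was clipped at level $l$, that is, $\Delta_l(x)=\alpha_l$ and $\Delta_l(y)=\beta_l$. At the next level, $\Delta_{l+1}(x)\leq\alpha_{l+1}$ and $\Delta_{l+1}(y)\geq\beta_{l+1}$. Put $\theta=\tau+B\alpha_l-\alpha_{l+1}$. By \eqref{eq:gap},
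\[
\ip{d}{x}\geq\theta>\tau+B\beta_l-\beta_{l+1}\geq\ip{d}{y}.
\]
A sum game with $u_i=d_ix_i$, $v_i=d_iy_i$ and $R=O(n^2)$ yields an $i$ with $d_ix_i>d_iy_i$. Then $x_i=1$ and $y_i=0$.
\end{proof}

\section{Finding a break}
\label{sec:search}

In this section $\alpha$ and $\beta$ are any sequences with indices in $\IY{0}{L}$ and entries in $\IY{0}{U}$, such that $\delta=\beta-\alpha$ satisfies $\delta_0=0<\delta_L$. We do \emph{not} assume that $\delta\geq0$. The goal is to find a break with $O(\lambda)$ bits, where $\lambda=\log_2(2UL)$.

\subsection{Notations.}

Let $K=\lceil\log_{12/11}(2UL^2)\rceil=O(\lambda)$, and let $D=2UL\cdot4^K$. A \emph{form} is a public vector $C\geq0$, indexed by $\IY{0}{L}$, whose entries are multiples of $1/D$ and at most $2^{K+1}$. Its \emph{value} is $\ip{C}{\delta}$.

To \emph{open} $C$, Alice sends $\ip{C}{\alpha}$ and Bob sends $\ip{C}{\beta}$. This takes $O(\lambda)$ bits and makes the value public. All the sum games below have $k\leq L+1+K$ and $R=2^{O(\lambda)}$, so they too take $O(\lambda)$ bits each.

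\subsection{Exact and modular evaluation.}

\begin{lemma}\label{lem:sign}
Let $C$ be an opened form with nonzero value. With $O(\lambda)$ bits the players can find an index $l$ such that $C_l>0$ and $\delta_l$ has the sign of $\ip{C}{\delta}$.
\end{lemma}
\begin{proof}
If the value is negative, play the sum game with $u_l=DC_l\alpha_l$, $v_l=DC_l\beta_l$ and $\theta=D\ip{C}{\alpha}$. It returns an $l$ with $C_l\alpha_l>C_l\beta_l$. If the value is positive, negate $u$, $v$ and $\theta$.
\end{proof}

To \emph{test} a form, the players open it. If its value is negative, they use Lemma~\ref{lem:sign} to find an $l$ with $\delta_l<0$, and they stop. This $l$ is a break, since $\delta_L>0$ rules out $l=L$. Thus a test either finishes the job or shows that the value is nonnegative.

We can afford only a constant number of tests, so the search uses a cheaper operation. To \emph{probe} a form $C$, Alice computes $a=\lfloor10\ip{C}{\alpha}\rfloor$, Bob computes $b=\lfloor10\ip{C}{\beta}\rfloor$, and they exchange these numbers modulo $40$. This takes $12$ bits. Let $\rho\in\IY{0}{39}$ be the residue of $b-a$. The form is \emph{accepted} if $\rho\leq9$, and \emph{rejected} otherwise. The integer $\omega=(b-\rho-a)/40$ is its \emph{wrap count}. The players know $\rho$, but not $\omega$.

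\begin{lemma}\label{lem:probe}
Let $Q$ be the value of a probed form. If the form is accepted, then $4\omega-\frac1{10}<Q<4\omega+1$. If it is rejected, then $Q<0$ or $Q>\frac9{10}$.
\end{lemma}
\begin{proof}
We have $|10Q-(b-a)|<1$ and $b-a=40\omega+\rho$. For $0\leq\rho\leq9$ this is the first claim. If $0\leq Q\leq\frac9{10}$, then the integer $b-a$ lies in $\IY{0}{9}$, so the form is accepted.
\end{proof}

\subsection{Certifying a chain of probes.}

A \emph{chain} is a sequence of forms $W_0,\ldots,W_J$ with $J\leq K$, such that
\begin{itemize}
\item $\ip{W_0}{\delta}<1$,
\item $W_1,\ldots,W_J$ were probed and accepted, and
\item $W_{j+1}\leq2W_j$ and $2W_j-W_{j+1}$ is a form, for all $j<J$.
\end{itemize}
If $\delta\geq0$, induction shows that no form of a chain wraps around. The next lemma makes this induction effective. Checking the steps by binary search would cost $O(\lambda\log\lambda)$ bits, and a single sum game avoids that loss.

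\begin{lemma}\label{lem:chain}
Given a chain $W_0,\ldots,W_J$, with $O(\lambda)$ bits the players either find a break or learn that $\ip{W_J}{\delta}<1$.
\end{lemma}
\begin{proof}
Let $Q_j=\ip{W_j}{\delta}$. The players open $W_J$, and they are done if $Q_J<1$. So assume that $Q_J\geq1$, and hence $J\geq1$.

For $j\geq1$, let $a_j,b_j,\rho_j,\omega_j$ be the numbers from the probe of $W_j$, and put $c_j=b_j-\rho_j$. Put $a_0=c_0=\omega_0=0$. Alice knows every $a_j$, Bob knows every $c_j$, and $c_j-a_j=40\omega_j$. By Lemma~\ref{lem:probe} and the condition on $W_0$,
\begin{equation}\label{eq:wrap}
Q_j<4\omega_j+1\quad(j\geq0),\qquad\qquad Q_j>4\omega_j-\tfrac1{10}\quad(j\geq1).
\end{equation}
In particular $\omega_J>0$, so $c_J>a_J$. These two numbers are public, because $W_J$ is open. For $j\in\IY{0}{J-1}$, define
\[
u_j=2^{J-1-j}(2a_j-a_{j+1}),\qquad v_j=2^{J-1-j}(2c_j-c_{j+1}).
\]
Since $J\leq K$, these integers have absolute value $2^{O(\lambda)}$. The sums telescope to $\sum_ju_j=-a_J$ and $\sum_jv_j=-c_J<-a_J$. The sum game with $\theta=-a_J$ therefore returns a $j$ with $u_j>v_j$, which means that $\omega_{j+1}>2\omega_j$.

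Wrap counts are integers, so $\omega_{j+1}\geq2\omega_j+1$. By \eqref{eq:wrap},
\[
Q_{j+1}>8\omega_j+4-\tfrac1{10}>2(4\omega_j+1)>2Q_j .
\]
Thus the form $2W_j-W_{j+1}$ has negative value, and testing it gives a break.
\end{proof}

\subsection{The protocol.}

\subsubsection{Search.}

The players maintain an index $r$, a form $V$ that is positive exactly on $\IY{0}{r-1}$, and a chain. The \emph{mass} of $V$ is $\mu=\sum_{l<r}1/V_l$. Initially $r=L$, every positive entry of $V$ is $1/(2UL)$, and the chain consists of $W_0=V$. Note that $\ip{W_0}{\delta}\leq\frac12$. While $\mu>1$, they perform the following round.
\begin{enumerate}
\item Let $m$ be the least index with $\sum_{l\leq m}1/V_l\geq\mu/2$.
\item Let $V'_l=2V_l$ for $l\leq m$, and $V'_l=\frac34V_l$ for $l>m$. Probe $V'$.
\item If $V'$ is accepted, set $V\leftarrow V'$ and append it to the chain.
\item If $V'$ is rejected, set $r\leftarrow m$, and set $V_l\leftarrow0$ for all $l\geq m$.
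\end{enumerate}

\subsubsection{Analysis.}

\begin{lemma}\label{lem:rounds}
The search ends after at most $K$ rounds, whatever the outcomes of the probes. At the end, $V_l\geq1$ for all $l<r$.
\end{lemma}
\begin{proof}
The initial mass is $2UL^2$. By the choice of $m$, a rejection leaves less than half of the mass. For an acceptance, let $\mu'\geq\mu/2$ be the mass of the indices up to $m$. The new mass is
\[
\tfrac12\mu'+\tfrac43(\mu-\mu')\leq\tfrac14\mu+\tfrac23\mu=\tfrac{11}{12}\mu .
\]
So $\mu\leq1$ after at most $K$ rounds, and then each term $1/V_l$ is at most $1$.
\end{proof}

Every entry of $V$ or $V'$ arises from $1/(2UL)$ by at most $K$ multiplications by $2$, $\frac34$ or $0$. Hence these vectors are forms, and so are the nonnegative differences tested below. Also, $V$ is always at most the last form $W_j$ of the chain, since a rejection only lowers $V$. It follows that the next accepted form satisfies $V'\leq2V\leq2W_j$, so the sequence is indeed a chain.

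\begin{lemma}\label{lem:bound}
Let $V^\circ$ be the form $V$ at any given moment of the search. With $O(\lambda)$ bits the players either find a break or learn that $\ip{V^\circ}{\delta}<1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:chain} to the chain $W_0,\ldots,W_J$ as it stood at that moment. Then test $W_J-V^\circ\geq0$. If no break was found, then $\ip{V^\circ}{\delta}\leq\ip{W_J}{\delta}<1$.
\end{proof}

\begin{theorem}\label{thm:break}
The players can find a break with $O(\log(2UL))$ bits.
\end{theorem}
\begin{proof}
They run the search, which takes at most $12K$ bits. Let $r$ and $V$ be the final index and form. The rest of the protocol has two steps, and it stops as soon as a break is found.

\emph{Step 1: find $p\leq r$ with $\delta_p>0$.} If no probe was rejected, then $r=L$ and $p=L$ will do. Otherwise, consider the last rejection. In that round $m=r$. Let $V^\circ$ be the form at the start of the round, and let $V'$ be the rejected form.

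The players test $V'$. Its value is then nonnegative, so it exceeds $\frac9{10}$ by Lemma~\ref{lem:probe}. Next they apply Lemma~\ref{lem:bound} to $V^\circ$. The form $C=V'-\frac34V^\circ$ vanishes beyond index $r$, and
\[
\ip{C}{\delta}>\tfrac9{10}-\tfrac34>0 .
\]
They open $C$, and Lemma~\ref{lem:sign} gives $p$.

\emph{Step 2: find a break.} Since $\delta_0=0$, we have $p\geq1$. The players open $e_{p-1}$ and $e_p$. If $\delta_{p-1}\leq0$, then $p-1$ is a break.

Otherwise $\delta_{p-1}\geq1$, and they apply Lemma~\ref{lem:bound} to $V$. As $p-1<r$, Lemma~\ref{lem:rounds} shows that $V-e_{p-1}$ is a form. Its value is
\[
\ip{V}{\delta}-\delta_{p-1}<1-1=0,
\]
so testing it gives a break.

The two steps use a constant number of openings and sum games, which is $O(\lambda)$ bits in total.
\end{proof}

\begin{theorem}[Main theorem]\label{thm:main}
Every weighted threshold function of $n$ variables with nonnegative weights has a monotone formula of depth $O(\log n)$ and size $n^{O(1)}$.
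\end{theorem}
\begin{proof}
The players form the sequences of Section~\ref{sec:reduce}, for which $U=n+1$ and $L=O(n^3)$. Theorem~\ref{thm:break} finds a break with $O(\log n)$ bits, and Lemma~\ref{lem:break} then solves the game of $f$. Now apply Theorem~\ref{thm:kw}.
\end{proof}

\section{Constructing the formula}
\label{sec:construct}

The usual proof of Theorem~\ref{thm:kw} prunes the messages that no input produces, and recognizing those messages may be hard. We keep all the messages instead, and stop a player whose statements contradict each other. This is enough because the analysis above looks at the inputs only through the opened forms.

\subsection{Auditing the players.}

We add a few openings to the protocol. After the sum game of Lemma~\ref{lem:sign} the players open $e_l$, and after that of Lemma~\ref{lem:chain} they open $W_j$ and $W_{j+1}$. The exchange in Lemma~\ref{lem:break} counts as opening $e_l$ and $e_{l+1}$. The cost is still $O(\log n)$ bits.

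Now let the players send arbitrary bits. Alice's \emph{domain} is the set of real vectors $\alpha^*\in[0,n]^{L+1}$ with $\alpha^*_0=1$ and $\alpha^*_L=0$. Bob's domain is the set of real vectors $\beta^*\in[1,n+1]^{L+1}$ with $\beta^*_0=1$. A player \emph{passes the audit} if that player's messages are well formed and satisfy the following conditions.
\begin{enumerate}
\item[(i)] Some vector in the player's domain gives every opened form the number that the player announced for it.
\item[(ii)] The number announced for each opened unit vector is an integer.
\item[(iii)] If an opened form was also probed, then the residue sent agrees with the announced number.
\item[(iv)] For each completed sum game of Lemma~\ref{lem:sign} or Lemma~\ref{lem:chain}, the player's half of the conclusion ($u_j\geq h$ for Alice, $v_j<h$ for Bob) holds for the announced numbers.
\end{enumerate}
Condition (iv) is checked once the openings that follow the game are done. Condition (i) is a linear program, so an audit takes polynomial time. After each opening we audit Alice and then Bob, and the first failure ends the run.

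\begin{lemma}\label{lem:audit}
Suppose that both players pass every audit. Then each sum game of Section~\ref{sec:search} starts with announced totals $\sum_ju_j\geq\theta>\sum_jv_j$, and the run reaches the sum game of Lemma~\ref{lem:break}. At that point the announced numbers satisfy \eqref{eq:gap} and $1\leq\beta_l\leq\alpha_l\leq n$.
\end{lemma}
\begin{proof}
The search ends for any residues, by Lemma~\ref{lem:rounds}. At any later moment, take vectors $\alpha^*,\beta^*$ as in (i), and let $\delta^*=\beta^*-\alpha^*$. Besides linearity, the proofs of Section~\ref{sec:search} and the derivation of the two stated inequalities use only the following facts about the sequences.
\begin{itemize}
\item The ranges of the entries, the relation $\delta_0=0<\delta_L$, and the bound $\ip{W_0}{\delta}<1$. These hold for $\alpha^*,\beta^*$ by the choice of the domains.
\item Integrality of $\delta_{p-1}$ in Theorem~\ref{thm:break} and of $\delta_l$ in Lemma~\ref{lem:break}. These coordinates are opened, so (ii) applies.
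\item Lemma~\ref{lem:probe} for $W_J$, $W_j$, $W_{j+1}$ and the last rejected form. These forms are opened, so (iii) applies.
\item The conclusions of the sum games, which are given by (iv).
\end{itemize}
Hence each deduction about an announced number is valid, with $\delta^*$ in place of $\delta$.
\end{proof}

\begin{theorem}\label{thm:explicit}
Given rational weights $w\geq0$ and a threshold $T$, one can compute a monotone formula of depth $O(\log n)$ for $f$ in time polynomial in the input length.
\end{theorem}
\begin{proof}
Take the tree of all runs of the audited protocol. A bit sent by Alice becomes an $\vee$ gate, and a bit sent by Bob becomes an $\wedge$ gate. A leaf where Alice fails an audit gets the constant $0$, and a leaf where Bob fails gets $1$.

By Lemma~\ref{lem:audit}, every other leaf is an outcome $(i,h)$ of the last sum game. It gets the function ``$d_iz_i\geq h$'', which is $z_i$ or a constant. The tree has depth $O(\log n)$, and each node takes polynomial time to compute.

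Let $f(z)=1$. Suppose that Alice plays honestly with $x=z$, while Bob is arbitrary. She passes every audit, where (iv) follows from the last sentence of Lemma~\ref{lem:sum}. If Bob fails an audit, the leaf is $1$. Otherwise the last sum game starts with $\alpha_l\geq1$. Her deficit at level $l$ was then not clipped, so $\ip{d}{z}\geq\theta$ as in Lemma~\ref{lem:break}. She can therefore force a leaf with $d_iz_i\geq h$. Thus Alice's choices at the $\vee$ gates lead to a true leaf against all choices at the $\wedge$ gates, and the formula is true on $z$.

Let $f(z)=0$, and suppose that Bob plays honestly with $y=z$. He passes every audit. If Alice fails one, the leaf is $0$. Otherwise the last sum game starts with $\beta_l\leq n$ and with \eqref{eq:gap}, so $\ip{d}{z}<\theta$. He forces a leaf with $d_iz_i<h$, and the formula is false on $z$.
\end{proof}

\section{Applications and extensions}
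\label{sec:apps}

\subsection{Weighted secret sharing.}

A secret sharing scheme for $f$ is \emph{perfect} if every coalition accepted by $f$ recovers the secret, and the shares of every other coalition have a distribution that does not depend on the secret.

\begin{corollary}
Let $f$ be a weighted threshold function of $n$ variables with nonnegative weights, and let $G$ be a finite abelian group. There is a perfect secret sharing scheme for $f$, with secrets in $G$, whose shares consist of $n^{O(1)}$ elements of $G$ in total. The scheme is linear, and for rational weights it can be set up and run in polynomial time.
\end{corollary}
\begin{proof}
Remove the constants from the formula, and use the scheme of Benaloh and Leichter \cite{BL}, which is perfect for every monotone formula. It passes the secret down from the root. An $\vee$ gate gives its value to both children. An $\wedge$ gate with value $s$ gives a uniformly random $g\in G$ to one child and $s-g$ to the other. Party $i$ receives the values at the leaves labeled $z_i$. There is one group element per leaf, so the claims follow from Theorems~\ref{thm:main} and~\ref{thm:explicit}.
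\end{proof}

\subsection{Circuits of unbounded fan-in.}

\begin{corollary}
Every weighted threshold function with nonnegative weights has a monotone AND/OR circuit of polynomial size, unbounded fan-in and depth $O(\log n/\log\log n)$.
\end{corollary}
\begin{proof}
Assume that $n\geq4$, and cut the formula into layers of $\lfloor\log_2\log_2 n\rfloor$ levels. Each piece is a monotone function of at most $\log_2 n$ inputs, so it is an OR of at most $n$ ANDs of these inputs.
\end{proof}

This depth is optimal even for majority, and even with negations \cite{Has86}.

\subsection{Monotone threshold circuits.}

\begin{corollary}
Consider a circuit of depth $d$ whose gates are weighted threshold functions with nonnegative weights and fan-in at most $s$, where $s\geq2$. Its function has a monotone formula of depth $O(d\log s)$.
\end{corollary}
\begin{proof}
Unfold the circuit into a tree, and replace each gate by the formula of Theorem~\ref{thm:main}.
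\end{proof}

In particular, such circuits of constant depth and polynomial size compute only functions in monotone $\mathsf{NC}^1$. One example is a system of polynomially many covering constraints $Az\geq b$ with $A\geq0$.

\end{document}
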